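\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[titletoc]{appendix}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
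\DeclareMathOperator{\im}{Im}

\title{\bf Transcendence of Cusp Radii for Non-arithmetic Fuchsian Groups via Modular Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of M\"oller and Zagier that the constant governing the Fourier expansions at a cusp of a non-arithmetic Fuchsian group with a modular embedding is transcendental. The result holds for trace fields of any degree and covers all non-arithmetic lattice Veech groups. We show that the absolute value of this constant is a product of algebraic powers of algebraic numbers, and that the exponents generate exactly the invariant trace field.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A modular embedding places the quotient of the upper half-plane $\HH$ by a Fuchsian group inside a Hilbert modular variety, even when the group is not arithmetic. We work with lattices $\Gamma<\SL_2(\R)$ having the following properties.
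\begin{enumerate}
\item[(1)] The curve $X_\Gamma=\Gamma\backslash\HH$ has at least one cusp.
\item[(2)] There is a totally real number field $K\subset\R$ such that a conjugate $\Gamma'$ of some finite index subgroup of $\Gamma$ lies in $\SL_2(\OK)$. We write $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_g$ for the embeddings of $K$.
\item[(3)] There are holomorphic maps $\varphi_1=\mathrm{id},\varphi_2,\dots,\varphi_g:\HH\to\HH$ with
\begin{equation}\label{equiv}
\varphi_j(\gamma z)=\sigma_j(\gamma)\,\varphi_j(z)\,,\qquad \gamma\in\Gamma'\,.
\end{equation}
\end{enumerate}
The map $(\varphi_1,\dots,\varphi_g)$ is the \emph{modular embedding}. These properties hold for all non-cocompact triangle groups \cite{CW}. They also hold for all lattice Veech groups, which uniformize Teichm\"uller curves \cite{Veech, McM1, Mol}.

The \emph{invariant trace field} $k\Gamma=\Q(\tr(\gamma)^2:\gamma\in\Gamma)$ does not change on passing to a subgroup of finite index \cite[Chapter 3]{MR}. By Takeuchi's criterion \cite{Tak}, a lattice satisfying (1) and (2) is arithmetic if and only if $k\Gamma=\Q$.

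\subsection*{The radius at a cusp}

The compactification $\overline X_\Gamma$ has a unique model over $\Qb$ in which the cusps and elliptic points are algebraic (see Section \ref{secnorm} and Proposition \ref{descent}). A cusp therefore has two kinds of local coordinates. One is a local parameter $t\in\Qb(\overline X_\Gamma)$. For the other, move the cusp to $\infty$, let $\lambda>0$ be its width, and put
\begin{equation*}
q=\ee(z/\lambda)\,,\qquad \ee(x):=e^{2\pi i x}\,.
\end{equation*}
The two are related by
\begin{equation}\label{defA}
t=Aq+O(q^2)\,,\qquad A\in\C^*\,.
\end{equation}
We call $\rho=|A|$ the \emph{radius} of $\Gamma$ at the cusp. It is independent of how the cusp was moved to $\infty$, and a change of $t$ multiplies it by an algebraic number.

The functions in $\Qb(\overline X_\Gamma)$ have algebraic coefficients when expanded in the variable $Aq$ (Corollary \ref{Qexp}). So their $n$-th Fourier coefficients lie in $A^n\Qb$, and the arithmetic nature of these coefficients depends on the single number $A$. The radius is the analogue at a cusp of the covering radius at an interior point, studied by Lang \cite{Lang} and by Wolfart and W\"ustholz \cite{WW}.

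\subsection*{The conjecture of M\"oller and Zagier}

For triangle groups the uniformizing differential equation is hypergeometric, and $A$ has a closed form \cite{Leh, Ral}. Using this, Wolfart \cite{Wol1, Wol2} proved that $A$ is transcendental in the non-arithmetic cases.

M\"oller and Zagier \cite{MZ} studied general modular embeddings with $K$ quadratic. They showed that $A$ is an algebraic multiple of $\alpha^{\beta}$, with $\alpha$ algebraic and $\beta\in K$, and they computed it for the Teichm\"uller curve of discriminant $17$. Their general result leaves open the degenerate possibility that this power is algebraic. They conjectured that $A$ is transcendental whenever $\Gamma$ is non-arithmetic. Tab.~\ref{tab} lists some known values.

\begin{table}[h]
\caption{Some radii. See Appendix \ref{app} for the Hecke groups and \cite{MZ} for the last row.}
\label{tab}
\renewcommand{\arraystretch}{1.6}
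\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$\Gamma$ & $k\Gamma$ & $\rho$\\ \hline
$(2,m,\infty)$, $m=3,4,6$ & $\Q$ & $1728,\ 256,\ 108$\\ \hline
$(2,5,\infty)$ & $\Q(\sqrt5)$ & $1600\sqrt5\,(2+\sqrt5)^{-\sqrt5}$\\ \hline
Veech group, discriminant $17$ & $\Q(\sqrt{17})$ & $2(3+\sqrt{17})\big(\tfrac{5-\sqrt{17}}2\big)^{(\sqrt{17}-1)/4}$\\ \hline
\end{tabular}
\end{center}
\end{table}

\subsection*{Transcendence via the Schwarz lemma}

In the cases above, transcendence is read off from an explicit value of $A$. We prove the conjecture without computing $A$, for fields $K$ of arbitrary degree, and in a sharper form.

\begin{thm}[Theorem \ref{main} below]\label{intro1}
Let $\Gamma$ satisfy \emph{(1)--(3)}, and let $\rho$ be its radius at any cusp. Then
\begin{equation*}
\rho=\alpha_1^{\beta_1}\cdots\alpha_s^{\beta_s}\qquad\text{with}\qquad \Q(\beta_1,\dots,\beta_s)=k\Gamma\,,
\end{equation*}
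where $\alpha_1,\dots,\alpha_s$ are multiplicatively independent positive algebraic numbers. For every embedding $\sigma\neq\mathrm{id}$ of $k\Gamma$ one has
\begin{equation}\label{ineq}
\rho<\alpha_1^{\sigma(\beta_1)}\cdots\alpha_s^{\sigma(\beta_s)}\,.
\end{equation}
The radius is algebraic if and only if $\Gamma$ is arithmetic.
\end{thm}

In particular the radius at one cusp determines the invariant trace field. For Fourier coefficients we obtain the following.

\begin{thm}[Theorem \ref{fourier} below]\label{intro2}
Let $\Gamma$ be non-arithmetic and satisfy \emph{(1)--(3)}. A meromorphic modular form of integral weight for $\Gamma$ whose Fourier coefficients at some cusp are all algebraic is constant. A holomorphic modular form of even weight has only finitely many nonzero algebraic Fourier coefficients.
\end{thm}

The first assertion also holds for the twisted modular forms of \cite{MZ}. The proof of Theorem \ref{intro1} has four steps.
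\begin{itemize}
\item Near the cusp each $\varphi_j$ induces a self-map $q\mapsto\kappa_jq+\cdots$ of the unit disk. The Schwarz lemma gives $|\kappa_j|\le1$, with equality exactly when $\sigma_j$ is the identity on $k\Gamma$.
\item The monomials occurring in Fourier expansions of Hilbert modular forms restrict to Laurent series in $t$ with algebraic coefficients.
\item Their leading coefficients express $\log\rho$ as a linear form in logarithms with coefficients in $K$. Applying $\sigma_j$ to these coefficients produces $\log\rho-\log|\kappa_j|$, which gives \eqref{ineq}.
\item If $\rho$ were algebraic, Baker's theorem would force the coefficients to be rational. This contradicts \eqref{ineq} unless $k\Gamma=\Q$.
\end{itemize}
For $g=2$, the algebraicity of the expansions and the resulting shape of $A$ are due to M\"oller and Zagier. The Schwarz lemma was applied to modular embeddings by Schmutz Schaller and Wolfart \cite{SW}, in order to compare traces with their conjugates. The new point here is that at a cusp it compares a linear form in logarithms with its conjugates.

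\subsection*{Outline of the paper}

Section \ref{seclocal} contains the function theory, namely the expansion of a modular embedding at a cusp and its uniqueness. In Section \ref{secalg} we prove the algebraicity statements in any degree. Section \ref{sectrans} combines the two with Baker's theorem. Appendix \ref{app} illustrates the result for Hecke groups and is not used in the proofs.

\section{Local expansions of modular embeddings}\label{seclocal}

\subsection{Normalizations}\label{secnorm}

By an \emph{algebraic model} of $\Gamma$ we mean a model of $\overline X_\Gamma$ over $\Qb$ in which the cusps and elliptic points are algebraic. Finite \'etale covers of a curve over $\Qb$ are defined over $\Qb$. So are isomorphisms between two hyperbolic curves over $\Qb$, since there are only finitely many of them. Hence an algebraic model is unique if it exists.

Let $\Gamma'<\Gamma$ have finite index. By comparing both groups with a torsion-free normal subgroup of finite index, we see that one has an algebraic model if and only if the other does. The covering $\overline X_{\Gamma'}\to\overline X_\Gamma$ is then defined over $\Qb$. If it has ramification index $e$ at the cusp, the constants in \eqref{defA} satisfy
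\begin{equation}\label{comm}
A_\Gamma\in\Qb^{\,*}\cdot A_{\Gamma'}^{\,e}\,.
\end{equation}

Consider the principal congruence subgroup
\begin{equation*}
\Delta=\{\gamma\in\SL_2(\OK):\gamma\equiv1 \bmod 3\}\,.
\end{equation*}
If a root of unity $\zeta$ is an eigenvalue of an element of $\Delta$, then $(\zeta-1)/3$ is an algebraic integer all of whose conjugates have modulus less than $1$. Thus $\zeta=1$. In particular $\Delta$ is torsion-free and its parabolic elements are unipotent.

The cusps of the group $\Gamma'$ in (2) lie in $\mathbb P^1(K)$. Any one of them can be moved to $\infty$ by some $h\in\SL_2(K)$, which replaces $\varphi_j$ by $\sigma_j(h)\circ\varphi_j\circ h^{-1}$. The group $h\Gamma'h^{-1}$ has a finite index subgroup inside $\Delta$. If $K=\Q$, we may replace it by a real quadratic field and take $\varphi_2=\mathrm{id}$.

For the rest of this section and in Section \ref{secalg} we therefore assume that
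\begin{equation}\label{normal}
g\ge2\,,\qquad \Gamma\subset\Delta\,,\qquad \text{\eqref{equiv} holds on }\Gamma\,,\qquad\text{the chosen cusp is }\infty\,.
\end{equation}
Then $\lambda\in3\OK$. We put $\lambda_j=\sigma_j(\lambda)$ and $X=X_\Gamma$.

\subsection{The Schwarz lemma at a cusp}

\begin{lem}\label{schwarz}
Let $\psi:\HH\to\HH$ be holomorphic, with $\psi(w+1)=\psi(w)+\mu$ for some real $\mu\ne0$. Then $\mu>0$ and
\begin{equation*}
\psi(w)=\mu w+c+\sum_{n\ge1}b_n\,\ee(nw)\,,\qquad \im c\ge0\,.
\end{equation*}
If $\im c=0$, then $\psi(w)=\mu w+c$.
\end{lem}
\begin{proof}
The function $h=\ee(\psi(w)/|\mu|)$ depends only on $x=\ee(w)$, and $0<|h|<1$ on the punctured unit disk. So it extends holomorphically to $x=0$. Its order there equals its winding number, which is $\mu/|\mu|$. Hence $\mu>0$ and the zero is simple.

The function $h(x)/x$ has no zeros, and its logarithm gives the stated expansion, with $h'(0)=\ee(c/\mu)$. By the Schwarz lemma $|h'(0)|\le1$, and equality forces $h$ to be a rotation.
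\end{proof}

We apply the lemma to $\psi(w)=\varphi_j(\lambda w)$. It shows that $\lambda$ is totally positive and that
\begin{equation}\label{defv}
2\pi i\,\frac{\varphi_j(z)}{\lambda_j}=2\pi i\,\frac z\lambda+v_j(q)\,,
\end{equation}
where $v_j$ is holomorphic on the unit disk and $v_1=0$. Put $\kappa_j=\exp v_j(0)$.

\begin{prop}\label{kappa}
One has $|\kappa_j|\le1$, with equality if and only if $\sigma_j$ is the identity on $k\Gamma$.
\end{prop}
\begin{proof}
The inequality is Lemma \ref{schwarz}. In case of equality, the lemma shows that $\varphi_j$ is an automorphism of $\HH$. Conversely, an automorphism intertwining two translations has the form $az+b$ with $a,b$ real, and then $|\kappa_j|=1$. It remains to show that $\varphi_j$ is an automorphism if and only if $\sigma_j$ is the identity on $k\Gamma$.

If $\varphi_j$ is an automorphism, then by \eqref{equiv} the matrix $\sigma_j(\gamma)$ is conjugate to $\pm\gamma$. So $\sigma_j$ fixes every $\tr(\gamma)^2$.

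For the converse we argue as in \cite{SW}. Let $\gamma\in\Gamma$ be hyperbolic and let $z$ lie on its axis. If $\sigma_j$ fixes $\tr(\gamma)^2$, then $\sigma_j(\gamma)$ has the same translation length as $\gamma$. For the hyperbolic distance $d$ this gives
\begin{equation*}
d\big(\varphi_j(z),\varphi_j(\gamma z)\big)=d\big(\varphi_j(z),\sigma_j(\gamma)\varphi_j(z)\big)\ge d(z,\gamma z)>0\,.
\end{equation*}
By the equality case of the Schwarz--Pick lemma, $\varphi_j$ is an automorphism.
\end{proof}

\subsection{Uniqueness of the embedding}

\begin{lem}\label{unique}
A non-cocompact lattice contained in $\Delta$ has at most one modular embedding.
\end{lem}
\begin{proof}
Suppose that $\varphi\ne\psi$ both satisfy \eqref{equiv} for the same $j$. The function
\begin{equation*}
u=\frac{|\varphi-\psi|^2}{\im\varphi\,\im\psi}
\end{equation*}
is invariant under the lattice. It is subharmonic, because $\log|\varphi-\psi|$, $-\log\im\varphi$ and $-\log\im\psi$ are.

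Move any cusp to $\infty$ by an element of $\SL_2(K)$. By Lemma \ref{schwarz}, the difference $\varphi-\psi$ is bounded near the cusp, while $\im\varphi$ and $\im\psi$ tend to infinity. So $u$ tends to $0$ at every cusp. The maximum principle gives $u=0$, a contradiction.
\end{proof}

\section{Algebraicity of local expansions}\label{secalg}

\subsection{Review of Hilbert modular varieties}

Let $L\subset K$ be the dual of $3\OK$ for the trace form, and let $L^+$ be its set of totally positive elements. For $\nu\in L$ and $\tau\in\HH^g$, write $\mathbf q^\nu=\ee(\sum_j\sigma_j(\nu)\tau_j)$.

For even $k\ge0$, let $M_k$ be the space of Hilbert modular forms of parallel weight $k$ for $\Delta$. Each $F\in M_k$ has an expansion
\begin{equation*}
F=a(0)+\sum_{\nu\in L^+}a(\nu)\,\mathbf q^\nu\,.
\end{equation*}
Its coefficients are constant on the orbits of $U=\{\varepsilon^2:\varepsilon\in\OK^*,\ \varepsilon\equiv1\bmod3\}$. Let $M_k(\Qb)$ consist of the forms with algebraic coefficients. We shall use three standard facts.
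\begin{enumerate}
\item[(H1)] The manifold $Y=\Delta\backslash\HH^g$ is the complement of finitely many points in the normal projective variety $\operatorname{Proj}\bigoplus_kM_k$ \cite{BB}. Since $g\ge2$, every meromorphic function on $Y$ is rational. Every holomorphic map from a smooth algebraic curve to $Y$ is algebraic \cite{Bor}.
\item[(H2)] One has $M_k=M_k(\Qb)\otimes_{\Qb}\C$ \cite{Shi, Rap}.
\item[(H3)] Let $\Delta_u\subset\Delta$ be the subgroup of translations. For $\nu\in L^+$ and even $k\ge4$, the Poincar\'e series
\begin{equation*}
P_{k,\nu}(\tau)=\sum_{\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Delta_u\backslash\Delta}\ \prod_j\big(\sigma_j(c)\tau_j+\sigma_j(d)\big)^{-k}\ \mathbf q^\nu(\gamma\tau)
\end{equation*}
converges absolutely and locally uniformly to a cusp form \cite[Chapter 1]{Gar}.
\end{enumerate}
By (H2), the ring $\bigoplus_k M_k(\Qb)$ defines a model of $Y$ over $\Qb$. The action of $\Aut(\C/\Qb)$ on $\C(Y)$ is its action on Fourier coefficients.

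\begin{lem}\label{foliation}
The subbundle $\FF=\ker d\tau_1$ of the tangent bundle of $Y$ is algebraic and defined over $\Qb$.
\end{lem}
\begin{proof}
The operator $D_j=\frac1{2\pi i}\partial/\partial\tau_j$ multiplies $\mathbf q^\nu$ by $\sigma_j(\nu)$, so it preserves algebraicity of Fourier coefficients. Choose algebraically independent $f_1,\dots,f_g\in\Qb(Y)$. Inverting the matrix $(D_jf_i)$ gives
\begin{equation*}
2\pi i\,d\tau_1=\sum_ib_i\,df_i\,,
\end{equation*}
where each $b_i$ is a quotient of Fourier series with algebraic coefficients. We may assume that $b_1\ne0$.

Elements of $\Delta$ multiply $d\tau_1$ by functions, so the ratios $b_i/b_1$ are $\Delta$-invariant. By (H1) they lie in $\C(Y)$. They are fixed by $\Aut(\C/\Qb)$, so they lie in $\Qb(Y)$. Thus, on a Zariski dense open set, $\FF$ is the kernel of a rational $1$-form defined over $\Qb$. The lemma follows by taking closures.
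\end{proof}

The next lemma uses the large weight limit of Poincar\'e series, as in \cite{KST}.

\begin{lem}\label{poincare}
Let $S$ be a finite set of $U$-orbits in $L^+$. For all large even $k$, there are forms in $M_k(\Qb)$ with constant term $0$ and with arbitrarily prescribed algebraic coefficients on the orbits in $S$.
\end{lem}
\begin{proof}
The terms of $P_{k,\nu}$ with $c=0$ add up to $\sum_{u\in U}\mathbf q^{u\nu}$. If $c\neq0$ and $\im\tau_j=2$ for all $j$, then $\prod_j|\sigma_j(c)\tau_j+\sigma_j(d)|\ge2$. Comparing with the series for $k=4$, we see that these terms contribute $O(2^{-k})$, uniformly for $\operatorname{Re}\tau$ in a compact set.

Hence, as $k\to\infty$, each Fourier coefficient of $P_{k,\nu}$ tends to the corresponding coefficient of $\sum_{u\in U}\mathbf q^{u\nu}$. Let $\nu$ run over representatives of $S$. For large $k$, the coefficient map from the forms with constant term $0$ to $\C^S$ is then surjective. By (H2) it is also surjective over $\Qb$.
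\end{proof}

\subsection{Descent of the curve}

The modular embedding induces a map $\Phi:X\to Y$, which is algebraic by (H1). The following statement is known in the setting of Kobayashi geodesics \cite{MV}; see \cite{McM2} for Teichm\"uller curves. We prove it in the form we need.

\begin{prop}\label{descent}
The curve $X$ and the morphism $\Phi$ are defined over $\Qb$.
\end{prop}
\begin{proof}
Call a morphism $\Psi:Z\to Y$ \emph{admissible} if $Z$ is a smooth connected affine curve, and $\Psi$ is proper and everywhere transverse to $\FF$. By Lemma \ref{foliation}, admissibility is preserved by $\Aut(\C/\Qb)$.

\paragraph{Step One: $\Phi$ is admissible.}
Transversality holds because $\varphi_1=\mathrm{id}$. A point close to a cusp of $X$ lies on a short loop around that cusp. By the Schwarz--Pick lemma, the image of this loop is short in the product of the Poincar\'e metrics. It is nontrivial in $\pi_1(Y)=\Delta$. Since the injectivity radius is bounded below on compact subsets of $Y$, the map $\Phi$ is proper.

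\paragraph{Step Two: every admissible morphism comes from a modular embedding.}
The universal cover of $Z$ maps non-constantly to $\HH$, so we can write $Z=G\backslash\HH$. Lift $\Psi$ to a map $(\psi_1,\dots,\psi_g):\HH\to\HH^g$, equivariant for a homomorphism $G\to\Delta$. By transversality $\psi_1$ has no critical point.

Fix a puncture of $Z$, and choose the coordinate $w$ on $\HH$ so that its stabilizer is generated by $w\mapsto w+1$. Let $\delta\in\Delta$ be the image of this generator. As $\im w\to\infty$,
\begin{equation*}
d\big(\psi_j(w),\sigma_j(\delta)\psi_j(w)\big)\le d(w,w+1)\longrightarrow0\,,
\end{equation*}
so no $\sigma_j(\delta)$ is hyperbolic. By Kronecker's theorem the eigenvalues of $\delta$ are roots of unity. Thus $\delta$ is unipotent, by Section \ref{secnorm}.

If $\delta=1$, each $\psi_j$ would descend to a map from a punctured disk to $\HH$. It would extend across the puncture with values in $\HH$, contradicting properness. So $\delta$ is parabolic.

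After composing $\psi_1$ with a real M\"obius transformation, we may apply Lemma \ref{schwarz}. It shows that, near the puncture, the pullback of the Poincar\'e metric by $\psi_1$ is asymptotic to the Poincar\'e metric in $w$. This pullback therefore defines a complete metric on $Z$. So $\psi_1$ is a local isometry from a complete surface to $\HH$. It is thus a covering map, and hence biholomorphic.

It follows that the image of $G$ in $\Delta$ is a non-cocompact lattice, with modular embedding $(\psi_j\circ\psi_1^{-1})_j$.

\paragraph{Step Three: counting.}
Lattices are finitely generated and $\Delta$ is countable. By Step Two and Lemma \ref{unique}, only countably many curves in $Y$ are images of admissible morphisms. So $C=\Phi(X)$ has countably many conjugates under $\Aut(\C/\Qb)$, and is therefore defined over $\Qb$. The same holds for its normalization $\widetilde C$.

The map $X\to\widetilde C$ is finite, and it is unramified because $\Phi$ is an immersion. Hence it is also defined over $\Qb$.
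\end{proof}

\subsection{Monomials along the curve}

Fix a local parameter $t\in\Qb(X)$ at the cusp $\infty$. For $\nu\in L$, put $n(\nu)=\Tr(\nu\lambda)\in\Z$. By \eqref{defv}, the restriction of $\mathbf q^\nu$ along the modular embedding is
\begin{equation}\label{defm}
m_\nu=q^{\,n(\nu)}\exp\Big(\sum_j\sigma_j(\nu\lambda)\,v_j(q)\Big)\,.
\end{equation}

\begin{prop}\label{monomial}
For every $\mu\in L$, the Laurent expansion of $m_\mu$ in $t$ has algebraic coefficients.
\end{prop}
\begin{proof}
Fix $N\ge1$ and put $B=\max_j|\sigma_j(\mu\lambda)|$. Choose an integer $M\ge N+(2g+1)B$ with $M\lambda^{-1}\in L$, and set
\begin{equation*}
\nu_0=M\lambda^{-1}\,,\qquad\nu_1=M\lambda^{-1}+\mu\,.
\end{equation*}
Both lie in $L^+$.

Let $u\in U$ with $u\neq1$. Since $u$ is totally positive of norm $1$, the inequality of arithmetic and geometric means shows that the integer $\Tr u-g$ is at least $1$. Hence $\Tr u+g\le(2g+1)(\Tr u-g)$, and for $i=0,1$ we get
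\begin{equation}\label{gap}
n(u\nu_i)-n(\nu_i)\ge M(\Tr u-g)-B(\Tr u+g)\ge N\,.
\end{equation}

Because $\lambda$ is totally positive, only finitely many $\xi\in L^+$ satisfy $n(\xi)<\max_i n(\nu_i)+N$. Let $S$ be the set of their orbits. Lemma \ref{poincare} provides $F_0,F_1\in M_k(\Qb)$, of the same weight and with constant term $0$, such that $F_i$ has coefficient $1$ on $U\nu_i$ and $0$ on the other orbits in $S$.

By \eqref{gap}, every term $a(\xi)\mathbf q^\xi$ of $F_i$ other than $\mathbf q^{\nu_i}$ has $n(\xi)\ge n(\nu_i)+N$. The restricted series $\sum a(\xi)m_\xi$ converges uniformly on a circle around $q=0$, hence also inside it. Therefore
\begin{equation*}
F_i(\varphi_1(z),\dots,\varphi_g(z))=m_{\nu_i}\big(1+O(q^N)\big)\,.
\end{equation*}
In particular $F_0$ does not vanish identically on the curve, and
\begin{equation*}
\Phi^*(F_1/F_0)=m_\mu\big(1+O(t^N)\big)\,.
\end{equation*}
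The left side lies in $\Qb(X)\subset\Qb((t))$ by Proposition \ref{descent}. So the first $N$ coefficients of $m_\mu$ are algebraic. Since $N$ is arbitrary, the proposition follows.
\end{proof}

\begin{cor}\label{Qexp}
Put $Q=Aq$. The elements of $\Qb(X)$ and the derivatives $\varphi_j'$ have expansions in $\Qb((Q))$.
\end{cor}
\begin{proof}
Put $y_j=t\frac d{dt}\big(\log q+v_j(q)\big)$. By \eqref{defm} and Proposition \ref{monomial},
\begin{equation*}
\sum_j\sigma_j(\nu\lambda)\,y_j=t\frac d{dt}\log m_\nu\in\Qb[[t]]\,,\qquad\nu\in L\,.
\end{equation*}
As $\nu$ runs over a basis of $L$, the matrix $(\sigma_j(\nu\lambda))$ is invertible over $\Qb$. Hence $y_j\in\Qb[[t]]$.

Since $Q=t+O(t^2)$ and $t\frac d{dt}\log Q=y_1$, we get $Q\in\Qb[[t]]$. Thus $\Qb((t))=\Qb((Q))$. Finally, \eqref{defv} gives $\varphi_j'=\lambda_jy_j/(\lambda y_1)$.
\end{proof}

\section{Transcendence via the Schwarz lemma}\label{sectrans}

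\subsection{Conjugating linear forms in logarithms}

Let $\LL\subset\R$ be the $\Q$-vector space of logarithms of positive algebraic numbers, and let $\BB\subset\C$ be its span over $\Qb$. Baker's theorem \cite[Theorem 2.1]{Baker} states that logarithms of algebraic numbers which are linearly independent over $\Q$ are linearly independent over $\Qb$. Hence $\BB\cong\Qb\otimes_\Q\LL$.

The group $\Gal(\Qb/\Q)$ therefore acts on $\BB$ through the coefficients:
\begin{equation}\label{action}
\sigma*\sum_i\beta_i\log\alpha_i=\sum_i\sigma(\beta_i)\log\alpha_i\,.
\end{equation}
When the $\alpha_i$ are multiplicatively independent, $\sigma$ fixes this element if and only if it fixes every $\beta_i$. In particular the invariants of the action are exactly $\LL$.

\subsection{The radius and the trace field}

\begin{thm}\label{main}
Let $\Gamma$ satisfy \emph{(1)--(3)}, and let $\rho$ be its radius at a cusp. Then $\log\rho\in\BB$. For every $\sigma\in\Gal(\Qb/\Q)$, the number $\sigma*\log\rho$ is real and
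\begin{equation}\label{mainineq}
\sigma*\log\rho\ \ge\ \log\rho\,,
\end{equation}
with equality if and only if $\sigma$ is the identity on $k\Gamma$. The radius is algebraic if and only if $\Gamma$ is arithmetic.
\end{thm}
\begin{proof}
By \eqref{comm}, passing to a subgroup of finite index multiplies $\log\rho$ by a positive rational number and adds an element of $\LL$. This affects none of the assertions, so we may assume \eqref{normal}. Put
\begin{equation*}
r_j=\log\rho-\log|\kappa_j|\,,\qquad j=1,\dots,g\,.
\end{equation*}
Note that $r_1=\log\rho$.

By \eqref{defA} and \eqref{defm}, the leading coefficient of $m_\nu$ as a series in $t$ is
\begin{equation*}
c_\nu=A^{-n(\nu)}\exp\Big(\sum_j\sigma_j(\nu\lambda)\,v_j(0)\Big)\,.
\end{equation*}
It is algebraic by Proposition \ref{monomial}, and hence so is $|c_\nu|$. The numbers $\sigma_j(\nu\lambda)$ are real and add up to $n(\nu)$, so
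\begin{equation*}
\sum_j\sigma_j(\nu\lambda)\,r_j=-\log|c_\nu|\in\LL\,.
\end{equation*}
Since $L\lambda$ spans $K$ over $\Q$, the $\Q$-linear map $\ell(\xi)=\sum_j\sigma_j(\xi)r_j$ sends $K$ into $\LL$.

Choose a $\Q$-basis $\log\alpha_1,\dots,\log\alpha_s$ of the image of $\ell$. The trace form is nondegenerate, so there are $\beta_i\in K$ with
\begin{equation*}
\ell(\xi)=\sum_i\Tr(\xi\beta_i)\log\alpha_i=\sum_j\sigma_j(\xi)\sum_i\sigma_j(\beta_i)\log\alpha_i\,,\qquad\xi\in K\,.
\end{equation*}
The maps $\sigma_1,\dots,\sigma_g$ are linearly independent over $\C$. Comparing coefficients gives
\begin{equation*}
r_j=\sum_i\sigma_j(\beta_i)\log\alpha_i\,.
\end{equation*}
Thus $\log\rho=r_1\in\BB$. If $\sigma$ restricts to $\sigma_j$ on $K$, then
\begin{equation}\label{key}
\sigma*\log\rho-\log\rho=r_j-r_1=-\log|\kappa_j|\,.
\end{equation}
Now \eqref{mainineq} and its equality case follow from Proposition \ref{kappa}.

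Finally, $\rho$ is algebraic if and only if $\log\rho\in\LL$, that is, if and only if every $\sigma$ fixes $\log\rho$. This means that $k\Gamma=\Q$, which is equivalent to arithmeticity.
\end{proof}

To deduce Theorem \ref{intro1}, write $\log\rho=\sum\beta_i\log\alpha_i$ with multiplicatively independent $\alpha_i$. The fields $\Q(\beta_1,\dots,\beta_s)$ and $k\Gamma$ are fixed pointwise by the same elements of $\Gal(\Qb/\Q)$, so they are equal. The inequality \eqref{ineq} is the strict case of \eqref{mainineq}.

Since all the inequalities point the same way, radii cannot cancel one another in a product.

\begin{cor}
Let $\rho_1,\dots,\rho_n$ be radii at arbitrary cusps of groups $\Gamma_1,\dots,\Gamma_n$ satisfying \emph{(1)--(3)}.
\begin{enumerate}
\item[(a)] The product $\rho_1\cdots\rho_n$ is transcendental unless all the $\Gamma_i$ are arithmetic.
\item[(b)] If $\rho_1^{a}/\rho_2^{b}$ is algebraic for some positive integers $a,b$, then $k\Gamma_1=k\Gamma_2$.
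\end{enumerate}
\end{cor}
\begin{proof}
By \eqref{mainineq}, an element $\sigma$ fixes $\sum\log\rho_i$ only if it fixes every term. This gives (a). In (b), the elements $\log\rho_1$ and $\log\rho_2$ have the same stabilizer.
\end{proof}

\subsection{Fourier coefficients}

Assume \eqref{normal}. Following \cite{MZ}, we allow a separate weight for each component of the embedding.

\begin{dfn}
A \emph{meromorphic twisted modular form} of weight $(k_1,\dots,k_g)\in\Z^g$ is a meromorphic function $f$ on $\HH$ which is meromorphic at the cusps and satisfies
\begin{equation}\label{twisted}
f(\gamma z)=\prod_j\big(\sigma_j(c)\varphi_j(z)+\sigma_j(d)\big)^{k_j}f(z)\,,\qquad\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma\,.
\end{equation}
Ordinary modular forms have weight $(k,0,\dots,0)$.
\end{dfn}

A different way of moving the cusp to $\infty$ multiplies $q$ by a number of modulus $1$. Passing to a subgroup of finite index replaces $q$ by a root of $q$. The following statement therefore contains Theorem \ref{intro2}.

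\begin{thm}\label{fourier}
Let $\Gamma$ be non-arithmetic. Fix $\zeta\in\C$ with $|\zeta|=1$, and write expansions at $\infty$ as $f=\sum a_n(\zeta q)^n$.
\begin{enumerate}
\item[(a)] If $f$ is a meromorphic twisted modular form and all $a_n$ are algebraic, then $f$ is constant.
\item[(b)] Let $f$ be an ordinary modular form of even weight, holomorphic on $\HH$ and meromorphic at the cusps. Let $W'\subset\C$ be a finite-dimensional $\Qb$-subspace. Then $a_n\in W'\setminus\{0\}$ for only finitely many $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $x=\zeta q$ and $A_1=A/\zeta$, so that $Q=A_1x$. By Theorem \ref{main}, the modulus $|A_1|=\rho$ is transcendental, and hence so is $A_1$. Write $D=q\,d/dq$.

(a) We may assume $f\ne0$. Differentiating \eqref{equiv} shows that $\theta_j=Dt/\varphi_j'$ is a meromorphic twisted form, with weight $2$ in the $j$-th place and $0$ elsewhere. Hence
\begin{equation*}
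f^2=R\prod_j\theta_j^{k_j}\qquad\text{for some }R\in\C(X)\,.
\end{equation*}
Let $G\in\C((Q))$ be the expansion of $f^2$. Since $A_1$ is transcendental, there is $\iota\in\Aut(\C/\Qb)$ with $\iota(A_1)=A_1/2$. Let $G^\iota$ denote the result of applying $\iota$ to the coefficients of $G$.

The series $G(A_1x)$ has algebraic coefficients, so it equals $G^\iota(A_1x/2)$. Consequently
\begin{equation*}
G^\iota(Q)=G(2Q)\,,\qquad G^{\iota^2}(Q)=G(4Q)\,.
\end{equation*}
By Corollary \ref{Qexp}, these two series are the expansions of $R^\iota\prod\theta_j^{k_j}$ and $R^{\iota^2}\prod\theta_j^{k_j}$. They are therefore meromorphic on $|Q|<\rho$, and $G$ continues meromorphically to $|Q|<4\rho$.

It follows that the modular function $R^\iota/R=G(2Q)/G(Q)$ is meromorphic on $|Q|<2\rho$. So it continues across the real axis. It is constant on each $\Gamma$-orbit, and these orbits accumulate at real points. Hence it is constant.

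Thus $G(2Q)$ is a constant multiple of $G(Q)$, which means that $f^2=Cq^n$ for some $C\ne0$ and $n\in\Z$. In \eqref{twisted}, take $c\ne0$ and $z=iy$ with $y\to\infty$. Then $|f(\gamma z)|$ has a finite nonzero limit. By \eqref{defv}, the modulus of the automorphy factor is comparable to a power of $y$. This forces $n=0$.

(b) Let $2k$ be the weight. Then $f\,(dz)^k$ is a regular algebraic $k$-differential on the affine curve $X$. It is a finite $\C$-linear combination of such differentials defined over $\Qb$. By Corollary \ref{Qexp}, there is a finite-dimensional $\Qb$-subspace $W\subset\C$ with $a_n\in A_1^nW$ for all $n$. It suffices to show that $A_1^nW\cap W'=0$ for large $n$.

Choose a basis of the $\Qb(A_1)$-span of $W+W'$. Define the degree of a nonzero vector as the largest degree of its coordinates, viewed as rational functions of $A_1$. Here the degree of a rational function is that of its numerator minus that of its denominator.

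Vectors of distinct degrees are linearly independent over $\Qb$, so the degree takes finitely many values on $W\setminus\{0\}$ and on $W'\setminus\{0\}$. Multiplication by $A_1^n$ raises the degree by $n$. This proves the claim.
\end{proof}

\begin{rem}
In \cite{MZ}, the constant is characterized by the existence of bases of twisted modular forms with algebraic coefficients in the variable $Aq$. By Theorem \ref{fourier}(a), any constant with this property is transcendental when $\Gamma$ is non-arithmetic. So the conjecture also holds in that formulation.

If $\Gamma$ is arithmetic, a real translation of $z$ makes $A=\rho$ algebraic, and all of $\Qb(X)$ then has algebraic Fourier coefficients. Among groups satisfying (1)--(3), arithmeticity is therefore equivalent to the existence of a non-constant modular function with algebraic Fourier coefficients in some normalization. Our argument says nothing about lattices without a modular embedding.
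\end{rem}

\begin{appendices}
\section{The radii of Hecke groups}\label{app}

For the triangle group $(2,m,\infty)$, let $J$ be the Hauptmodul with values $1,0,\infty$ at the three vertices, and take $t=1/J$. Put $a=\frac14-\frac1{2m}$ and $b=\frac14+\frac1{2m}$. In terms of the digamma function $\psi_0$, the classical formula for the radius (see \cite{Ral, Wol1}) is
\begin{equation*}
\log\rho=2\psi_0(1)-\tfrac12\big(\psi_0(a)+\psi_0(1-a)+\psi_0(b)+\psi_0(1-b)\big)\,.
\end{equation*}
For $m=3,4,6$ this gives $\rho=1728,\ 256,\ 108$. For $m=5$, Gauss's digamma formula gives
\begin{equation*}
\log\rho=2\log20-2\sum_{k=1}^{9}(-1)^k\cos\frac{2\pi k}5\,\log\Big(2\sin\frac{\pi k}{10}\Big)=\log(1600\sqrt5)-\sqrt5\,\log(2+\sqrt5)\,.
\end{equation*}

The action \eqref{action} changes only the coefficient $\sqrt5$ in front of the last logarithm. The conjugate is therefore larger, in agreement with \eqref{mainineq}. In the last row of Tab.~\ref{tab}, conjugating the exponent changes $\rho\approx7.48$ into approximately $41$.
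\end{appendices}

\end{document}
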